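# Tangential anchoring at the isotropic–nematic interface: de Gennes' problem for positive elastic anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Gennes predicted that the director is tangent to the isotropic–nematic interface when the anisotropic elastic constant $L$ is positive. We prove this for every $L>0$ in the full one-dimensional $Q$-tensor problem and classify the minimizers. For $0<L<(\sqrt{13}-2)/3$ we determine the three-dimensional surface tension and the sharp interface limit of the gradient flow. The limit is mean curvature flow, together with the Oseen–Frank flow under tangential anchoring and a curvature-induced boundary torque. Some restriction on $L$ is necessary. For large $L$ the one-dimensional interface is unstable, and a twisted interface costs $O(\log L)$ instead of the predicted order $\sqrt L$.

## 1. Introduction

Let $\mathcal S$ be the space of symmetric traceless $3\times3$ matrices. At the coexistence temperature, the normalized Landau–de Gennes energy on $\mathbb T^3$ is
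$$E_\varepsilon[Q]=\int W(\nabla Q)+\varepsilon^{-2}F(Q),$$
$$W(\nabla Q)=\tfrac12|\nabla Q|^2+\tfrac L2|\operatorname{div}Q|^2,\qquad F(Q)=\tfrac12|Q|^2-3\operatorname{tr}Q^3+\tfrac34|Q|^4,$$
where $L=L_2/L_1$. The wells are $0$ and $\mathcal N=\{n\otimes n-\frac13I:|n|=1\}$. They are nondegenerate: $F\ge c\operatorname{dist}^2(\cdot,\{0\}\cup\mathcal N)$. The $L^2$ gradient flow is
$$\partial_tQ=\mathcal LQ-\varepsilon^{-2}DF(Q),\tag{1.1}$$
where $-\mathcal LQ$ is the gradient of $\int W$. For $H^1$ data it has a unique global solution, smooth for $t>0$.

### Previous results

Using a uniaxial ansatz, de Gennes [1] predicted normal anchoring for $L<0$. For $L>0$ he predicted tangential anchoring, with surface tension $\frac19\sqrt{1+L/6}$.

- For $L=0$, the sharp interface limit of (1.1) is due to Fei–Wang–Zhang–Zhang [5] and Laux–Liu [6].
- For $L<0$, Lin–Wang–Zhang [3] proved the static prediction and Dong–Ren–Wang [2] proved the dynamic limit. Here the optimal profile is explicit and uniaxial.
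- For $L>0$, the normal profile is unstable (Park–Wang–Zhang–Zhang [7]). Numerical and formal work [9, 10] indicates a biaxial tangential profile, and tangential anchoring is stated as a conjecture in [4, Remark 4.2]. A monotone minimizer is known *within the diagonal tangential class* (see Wang–Wu [8]), but [8] leaves even its one-dimensional stability undecided.
- Tangential anchoring has been derived in vector-valued models, which exclude biaxiality [11, 12, 13].

We treat $L>0$ in the full tensor model.

### Results

For curves with $Q(-\infty)=0$ and $\operatorname{dist}(Q(z),\mathcal N)\to0$ as $z\to+\infty$, put
$$I[Q]=\int_{\mathbb R}\tfrac12|Q'|^2+\tfrac L2|Q'e_3|^2+F(Q)\,dz.$$

**Theorem 1.** *For every $L>0$, $I$ has a unique minimizer up to translations and rotations about $e_3$. It is*
$$Q_*=\operatorname{diag}\big(\tfrac12u_*+v_*,\ \tfrac12u_*-v_*,\ -u_*\big),$$
*where $u_*$ and $v_*$ increase strictly from $0$ to $\frac13$ and $\frac12$, respectively. In particular, the limiting director is tangential. The profile is biaxial outside a discrete set, and $\sigma:=I[Q_*]$ satisfies*
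$$c\sqrt{1+L}\le\sigma<\tfrac19\sqrt{1+L/6}$$
*with an absolute constant $c>0$.*

Define
$$m=\int|Q_*'|^2dz,\qquad \gamma=\int u_*'v_*\,dz,\qquad L_0=\frac{\sqrt{13}-2}{3}\approx0.535 .$$
The nematic region of a field $Q$ is $\Omega[Q]=\{|Q|>\frac12\}$.

**Theorem 2.** *Let $0<L<L_0$. If $|\Omega[Q_\varepsilon]\triangle\Omega|\to0$, then $\liminf\varepsilon E_\varepsilon[Q_\varepsilon]\ge\sigma\operatorname{Per}(\Omega)$. For every set $\Omega$ of finite perimeter, some such family satisfies $\varepsilon E_\varepsilon[Q_\varepsilon]\to\sigma\operatorname{Per}(\Omega)$.*

For a smooth open set $\Omega$ with boundary $\Gamma$, let $d$ be the signed distance, positive in $\Omega$, and let $\nu=\nabla d$. Put
$$\mathcal N_\nu=\{n\otimes n-\tfrac13I\in\mathcal N:n\cdot\nu=0\},\qquad \mathcal A(\Omega)=\{Q\in H^1(\Omega;\mathcal N):Q\in\mathcal N_\nu\text{ on }\Gamma\}.$$
Elements of $\mathcal A(\Omega)$ are extended by zero.

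**Theorem 3.** *Let $0<L<L_0$. Let $\Gamma_t=\partial\Omega_t$, $0\le t\le T$, be a smooth solution of the mean curvature flow*
$$\partial_td=\frac\sigma m\,\Delta d\quad\text{on }\Gamma_t.\tag{1.2}$$
*Let $Q_\varepsilon$ solve (1.1) with data $Q^0_\varepsilon\in H^1$, and assume*
$$\kappa_\varepsilon:=\varepsilon+\big(\varepsilon E_\varepsilon[Q_\varepsilon^0]-\sigma|\Gamma_0|\big)_++|\Omega[Q^0_\varepsilon]\triangle\Omega_0|\le1.$$

*(a) For all $t\le T$,*
$$|\Omega[Q_\varepsilon(t)]\triangle\Omega_t|+\big|\varepsilon E_\varepsilon[Q_\varepsilon(t)]-\sigma|\Gamma_t|\big|\le C\sqrt{\kappa_\varepsilon}.$$

*(b) If $\kappa_\varepsilon=O(\varepsilon)$, then every sequence $\varepsilon\to0$ has a subsequence along which $Q_\varepsilon\to Q$ in $C([0,T];L^2)$. The limit satisfies $Q(t)\in\mathcal A(\Omega_t)$ for every $t$, with a uniform $H^1(\Omega_t)$ bound. Such data exist for every $\Omega_0$.*

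*(c) Let $\bar Q=n\otimes n-\frac13I$ be a solution, smooth up to the boundary on $[0,T]$, of*
$$\begin{cases}\partial_t\bar Q-\mathcal L\bar Q\perp T_{\bar Q}\mathcal N&\text{in }\Omega_t,\\ n\cdot\nu=0,\qquad l\cdot\partial_\nu n=2L\gamma\,D^2d(n,l)&\text{on }\Gamma_t,\end{cases}\tag{1.3}$$
*where $l=\nu\times n$. Suppose $Q_\varepsilon^0$ is a recovery family for $\bar Q(0)$ as defined in Section 4, for example the explicit family (4.5). Then $Q_\varepsilon\to\bar Q$ in $C([0,T];L^2)$, and $Q_\varepsilon(t)\to\bar Q(t)$ in $H^1_{\rm loc}(\mathbb T^3\setminus\Gamma_t)$ for every $t$.*

The first line of (1.3) is the Oseen–Frank flow of [2]. The boundary torque comes from a surface energy $2L\gamma\int_\Gamma D^2d(n,n)$. The formal uniaxial computation in [4] contains this term with $\frac1{12}$ in place of $\gamma$.

**Theorem 4.** *(a) For all sufficiently large $L$, $Q_*(x_3)$ has negative second variation in a direction that is independent of $x_1$, periodic in $x_2$ and compactly supported in $x_3$.*

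*(b) For $L\ge2$ there is a smooth field $Q(x_2,x_3)$, periodic in $x_2$, equal to $0$ for $x_3\le0$ and to $e_1\otimes e_1-\frac13I$ for large $x_3$, whose energy per unit area (with $\varepsilon=1$) is at most $C\log L$. Here $C$ is absolute. Consequently Theorem 2 is false for large $L$.*

We do not claim that $L_0$ is the true threshold. Parts (a) and (b) of Theorem 3 allow point defects, which tangential anchoring forces on a spherical droplet. Part (c), like [2], assumes a smooth limit solution.

### Method

The main new tool is an explicit map that folds $\mathcal S$ onto diagonal matrices and decreases both the potential and the anisotropic metric. It produces two functions. The first, $\phi$, calibrates the energy. The second, $\chi$, calibrates the dissipation. Using both lets us extend the relative entropy method of [14, 6] to a profile whose energy and dissipation densities are not proportional. The use of a null Lagrangian is suggested by [3], although ours is different.

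Except in Section 6, constants may depend on $L$ and on the smooth limit objects, but not on $\varepsilon$.

## 2. The one-dimensional problem

Write
$$Q=\begin{pmatrix}u/2+v_1&v_2&w_1\\ v_2&u/2-v_1&w_2\\ w_1&w_2&-u\end{pmatrix},\qquad v,w\in\mathbb R^2\cong\mathbb C.$$
With $\rho=\frac12|Q|^2=\frac34u^2+|v|^2+|w|^2$, we have
$$F=\rho+3\rho^2-9\det Q,\qquad\det Q=u\big(|v|^2-\tfrac14u^2\big)-\tfrac u2|w|^2+\operatorname{Re}(\bar vw^2).\tag{2.1}$$
Set $\alpha=1+\frac{2L}3$ and
$$K(Q')=\tfrac12|Q'|^2+\tfrac L2\big(u'^2+\tfrac23|w'|^2\big).$$
The integrand of $I$ is then $K(Q')+\frac L6|w'|^2+F(Q)$. Let $f(u,v)$ be the restriction of $F$ to diagonal matrices, that is, to $w=0$ and real $v$.

### 2.1. The fold

Define
$$\tilde u=\tfrac14\Big(u+\sqrt{9u^2+8|w|^2}\Big),\qquad\tilde v=\sqrt{\rho-\tfrac34\tilde u^2}.$$

**Lemma 2.1.** *These functions are well defined, nonnegative and Lipschitz. They equal $\frac13$ and $\frac12$ on $\mathcal N$, and $f(\tilde u,\tilde v)\le F(Q)$. Along any $H^1$ curve, almost everywhere,*
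$$\tfrac34\tilde u'^2+\tilde v'^2\le\tfrac12|Q'|^2,\qquad\tilde u'^2+\tfrac13(\tilde u'-u')^2\le u'^2+\tfrac23|w'|^2.\tag{2.2}$$

*Proof.* Parametrize the half-plane of $(u,|w|)$ by
$$u=s\big(\tfrac13-\sin^2\vartheta\big),\qquad|w|=s\sin\vartheta\cos\vartheta,\qquad s\ge0,\quad 0\le\vartheta\le\tfrac\pi2 .$$
Together with $v_0=\frac s2\cos^2\vartheta$, these are the coordinates of the uniaxial tensor $Q_0=s(n\otimes n-\frac13I)$ with $n=(\cos\vartheta,0,\sin\vartheta)$. Substitution gives
$$\tilde u=s/3,\qquad\tilde v^2=|v|^2+y^2,\qquad y:=\sqrt{s^2/4-v_0^2}.$$
This proves that the functions are well defined and gives their values on $\mathcal N$.

Consider
$$\tilde u\big(\tilde v^2-\tfrac14\tilde u^2\big)-\Big[u\big(|v|^2-\tfrac14u^2\big)-\tfrac u2|w|^2+|v||w|^2\Big].$$
This is quadratic in $|v|$, with leading coefficient $s\sin^2\vartheta$ and linear coefficient $-2v_0s\sin^2\vartheta$. It vanishes at $|v|=v_0$, where both terms equal $\det Q_0$. Hence it equals $s\sin^2\vartheta\,(|v|-v_0)^2\ge0$. So the fold preserves $\rho$ and does not decrease the determinant. By (2.1), $f(\tilde u,\tilde v)\le F(Q)$.

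Next write $(v_0,y)=\frac s2(\cos\varphi,\sin\varphi)$. From $\cos\varphi=\cos^2\vartheta$ we get $d\varphi^2=\frac{4\cos^2\vartheta}{1+\cos^2\vartheta}d\vartheta^2\le2\,d\vartheta^2$. Therefore
$$\tfrac34d\tilde u^2+dy^2+dv_0^2=\tfrac13ds^2+\tfrac{s^2}4d\varphi^2\le\tfrac13ds^2+s^2d\vartheta^2=\tfrac12|dQ_0|^2=\tfrac34du^2+(d|w|)^2+dv_0^2 .$$
Cancel $dv_0^2$ and use $d\tilde v^2\le|dv|^2+dy^2$. This gives the first inequality in (2.2).

Finally, with $r=\sqrt{9u^2+8|w|^2}$,
$$\tilde u'^2+\tfrac13(\tilde u'-u')^2=\tfrac1{12}r'^2+\tfrac14u'^2\le u'^2+\tfrac23|w'|^2.\qquad\square$$

### 2.2. The diagonal profile

We have
$$f_u=\tfrac32u+\tfrac{27}4(u^2+u^3)-9v^2(1-u),\qquad f_v=2v(1+6\rho-9u),\qquad f_{uv}=-18v(1-u).$$
Thus $f_u\ge0$ when $u\ge\frac13$ and $0\le v\le\frac12$, and $f_v\ge0$ when $0\le u\le\frac13$ and $v\ge\frac12$. Since $f(\frac13,\frac12)=0$, it follows that
$$f(u,v)\ge f\big(\min(u,\tfrac13),\min(v,\tfrac12)\big)\qquad(u,v\ge0).\tag{2.3}$$

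Existence and monotonicity of the diagonal profile are known (see [8]). We include a short proof.

On the rectangle $[0,\frac13]\times[0,\frac12]$, $f$ vanishes only at $(0,0)$ and $(\frac13,\frac12)$. A continuous nonnegative potential with exactly two zeros on a compact convex set admits an action-minimizing connection between them [15]. Let $(u_*,v_*)$ minimize $\int\frac34\alpha u'^2+v'^2+f$ among connections in the rectangle, normalized by $u_*(0)=\frac16$.

By Lemma 2.1 and (2.3), folding and then truncating does not increase $I$. So every minimizer in the rectangle minimizes $I$ without constraints. It is therefore analytic and satisfies
$$\tfrac32\alpha u_*''=f_u,\qquad2v_*''=f_v,\qquad\tfrac34\alpha u_*'^2+v_*'^2=f.\tag{2.4}$$
By nondegeneracy of the wells, it converges exponentially at both ends, together with its derivatives.

Since $f_{uv}\le0$ on the rectangle, the componentwise maximum and minimum of the profile and one of its translates have total action at most $2\sigma$. Both are thus minimizers, and hence analytic. For $h>0$, the function $\max(u_*,u_*(\cdot+h))$ equals $u_*(\cdot+h)$ on an open set, and so everywhere. This gives $u_*'\ge0$. Likewise $v_*'\ge0$.

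Differentiate (2.4) and use $f_{uv}\le0$. Each of $y=u_*'$ and $y=v_*'$ satisfies $y''\le k^2y$ for some $k$, so $y>0$ by the strong maximum principle. Then $p=y'/y$ satisfies $p'\le k^2-p^2$ on all of $\mathbb R$. This forces $|p|\le k$, since otherwise $p$ would blow up in finite forward or backward time.

Consequently the functions defined by
$$g_1(u_*(z))=u_*'(z),\qquad g_2(v_*(z))=v_*'(z),$$
and extended by zero, are bounded and Lipschitz.

### 2.3. The two calibrations

From now on $g_1=g_1(\tilde u)$, $g_2=g_2(\tilde v)$ and $g=g_1+g_2$. Define
$$\chi=\tfrac32\int_0^{\tilde u}g_1+2\int_0^{\tilde v}g_2,\qquad\phi=\chi+L\int_0^{\tilde u}g_1,\qquad\psi=\tfrac\sigma m\chi-\phi,$$
$$\Theta=F-\tfrac34\alpha g_1^2-g_2^2,\qquad X(Q,R)=K(R)+F(Q)-D\phi(Q)\cdot R.$$

Each of $\tilde u,\tilde v$ is $C^1$ where it is positive, and $g_i(0)=0$. Hence $\chi,\phi\in C^1$. They vanish at $0$, and by (2.4) they equal $m$ and $\sigma$ on $\mathcal N$. Nondegeneracy of the wells gives
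$$\begin{gathered}|D\chi|+|D\phi|\le Cg\le C\sqrt F,\qquad F+|Q||D\chi|\le C(g+\Theta),\\ |\chi-m1_{\{|Q|>1/2\}}|+|\psi|\le CF.\end{gathered}\tag{2.5}$$

The functions $\tilde u,\tilde v$ are smooth near $\mathcal N$ and constant on it. So for $Q_0\in\mathcal N$, $R\in T_{Q_0}\mathcal N$ and antisymmetric $\omega$,
$$\begin{gathered}|D\phi(Q)\cdot R|+|D\chi(Q)\cdot R|\le C\sqrt{F(Q)}\,\min(1,|Q-Q_0|)\,|R|,\\ |D\chi(Q)\cdot[\omega,Q]|\le C|\omega|F(Q).\end{gathered}\tag{2.6}$$
The second bound follows from the first near $\mathcal N$, and from (2.5) elsewhere.

**Lemma 2.2.** *We have $\Theta\ge0$, and along any $H^1$ curve*
$$X(Q,Q')\ge c\big(|Q'-D\chi|^2+(\tilde u'-g_1)^2+(\tilde v'-g_2)^2+(\tilde u'-u')^2+\Theta\big).\tag{2.7}$$
*If a curve on $\mathbb R$ satisfies $X=0$, $\tilde u=u$ and $\tilde u(0)=\frac16$, then it is a rotation of $Q_*$ about $e_3$.*

*Proof.* By (2.4), the function $h(a,b)=f(a,b)-\frac34\alpha g_1(a)^2-g_2(b)^2$ vanishes along the profile, together with its gradient. Hence
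$$h(u_*(z_1),v_*(z_2))=\int_{z_1}^{z_2}\!\!\int_{z_1}^s(-f_{uv})(u_*(r),v_*(s))\,u_*'(r)\,v_*'(s)\,dr\,ds,$$
which is positive unless $z_1=z_2$. With Lemma 2.1 and (2.3), this gives $\Theta\ge0$. It also shows that if $\Theta=0$ and $\tilde u=u_*(z)$, then $\tilde v=v_*(z)$.

Expanding squares,
$$\begin{aligned}X={}&\big\{\tfrac12|Q'|^2-\tfrac34\tilde u'^2-\tilde v'^2\big\}+\tfrac L2\big\{u'^2+\tfrac23|w'|^2-\tilde u'^2\big\}\\&+\tfrac34\alpha(\tilde u'-g_1)^2+(\tilde v'-g_2)^2+\Theta.\end{aligned}$$
By (2.2), this controls every term in (2.7) except the first. The first inequality of (2.2) also gives
$$\tfrac12|D\chi|^2=\sup_R\big(D\chi\cdot R-\tfrac12|R|^2\big)\le\tfrac34g_1^2+g_2^2 .$$
So $\frac12|Q'-D\chi|^2$ is at most the first brace plus $\frac34(\tilde u'-g_1)^2+(\tilde v'-g_2)^2$. This proves (2.7).

In the equality case, $\tilde u=u$ forces $w=0$. The equation $u'=g_1(u)$ gives $u=u_*$, and $\Theta=0$ gives $|v|=v_*$. The first brace vanishes, so the argument of $v$ is constant. $\square$

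By continuity, $X(Q,R)\ge c|R-D\chi(Q)|^2$ for all $Q,R\in\mathcal S$.

**Proof of Theorem 1.** Every admissible curve satisfies
$$I[Q]=\sigma+\int X(Q,Q')+\tfrac L6|w'|^2.$$
A minimizer therefore has $X=0$. By (2.7), $\tilde u-u$ is constant, and it vanishes at $-\infty$. After a translation, Lemma 2.2 gives uniqueness.

The tensor $Q_*(z)$ is uniaxial only where $v_*=\frac32u_*$. On that line $f_v=2f_u$. If the relation held identically, (2.4) would give $Lu_*''\equiv0$, which is impossible. By analyticity it holds only on a discrete set.

The best uniaxial tangential profile has energy $\frac19\sqrt{1+L/6}$ and is not a minimizer. This gives the upper bound. For the lower bound,
$$\sigma\ge\sqrt{3\alpha}\int_0^{1/3}\big(\min_vf(u,v)\big)^{1/2}du.\qquad\square$$

## 3. The calibration in three dimensions

Assume $0<L<L_0$ throughout Sections 3–5.

For a unit vector $\nu$, define the objects of Section 2 with $\nu$ in place of $e_3$. Intrinsically, $u=-\nu\cdot Q\nu$ and $w=Q\nu+u\nu$. The scalar functions $\tilde u,\tilde v,\chi,\phi,X$ are invariant under simultaneous rotation of $\nu$ and their arguments.

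Decompose a gradient $P\in\mathbb R^3\otimes\mathcal S$ as
$$P=\nu\otimes M+Y(P),$$
where $M$ is the $(u,v)$-part of the normal component $P_\nu$. Thus $Y$ consists of all tangential derivatives and the normal derivative of $w$.

In a constant frame with $e_3=\nu$, write the components of $P$ as derivatives, let $\nabla'=(\partial_1,\partial_2)$, and put
$$a=\partial_3w,\qquad p=\nabla'u,\qquad b=(\partial_1v_1+\partial_2v_2,\ \partial_1v_2-\partial_2v_1).$$
For $\lambda<1$ define
$$N(P)=L\big(\partial_3u\operatorname{div}'w-p\cdot a\big)+\lambda\big(|b|^2-|\nabla'v|^2\big).$$
This form does not depend on the tangent frame. Since $|b|^2-|\nabla'v|^2=2\det\nabla'v$, it is a combination of $2\times2$ minors.

**Lemma 3.1.** *For $\lambda$ close to $1$, we have $W(P)+N(P)=K(P_\nu)+S(Y)$, where $S$ is a positive definite quadratic form.*

*Proof.* Since $\operatorname{div}Q=(a+b+\frac p2,\ \operatorname{div}'w-\partial_3u)$,
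$$\begin{aligned}2S={}&\tfrac L3|a|^2+2La\cdot\big(b-\tfrac p2\big)+\tfrac32|p|^2+2\lambda|b|^2+L\big|b+\tfrac p2\big|^2\\&+2(1-\lambda)|\nabla'v|^2+2|\nabla'w|^2+L(\operatorname{div}'w)^2.\end{aligned}$$
For $\lambda=1$, the minimum of the first line over $(p,b)$ is
$$\Big(\frac L3-L^2\,\frac{2+L}{3+2L}\Big)|a|^2.$$
The coefficient is positive exactly when $3L^2+4L<3$, that is, when $L<L_0$. Positive definiteness of the first line persists for $\lambda$ slightly below $1$. $\square$

Fix such a $\lambda$ and a smooth set $\Omega$. Choose $r_0$ so that $d$ is smooth on $\{|d|<2r_0\}$. Let $\zeta=\zeta(d)$ be smooth and supported in the tube $\{|d|<r_0\}$, with $\zeta=1-d^2$ near $\Gamma$ and $0\le\zeta<1$ off $\Gamma$. Then $d^2\le C(1-\zeta)$.

With $\nu=\nabla d$ and $\widetilde W=W+\zeta N$, define the *excess density*
$$\begin{aligned}\mu_\varepsilon(Q,P)&=\widetilde W(P)+\varepsilon^{-2}F-\varepsilon^{-1}\zeta\,D\phi\cdot P_\nu\\&=(1-\zeta)\big(W+\varepsilon^{-2}F\big)+\zeta\big(\varepsilon^{-2}X(Q,\varepsilon P_\nu)+S(Y)\big).\end{aligned}\tag{3.1}$$
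The form $\widetilde W$ is uniformly positive definite. Put
$$U(P)=\big(\sqrt{1-\zeta}\,P,\ \sqrt\zeta\,Y(P)\big),\qquad Z=P-\varepsilon^{-1}\zeta\,\nu\otimes D\chi .$$
Lemmas 2.2 and 3.1 give
$$|U|^2+|Z|^2+\varepsilon^{-2}d^2F\le C\mu_\varepsilon.\tag{3.2}$$
When $P=\nabla Q$, we may apply (2.7) along normal lines, because $\partial_\nu\nu=0$. This gives
$$\varepsilon^{-1}\zeta g=\zeta\,\partial_\nu(\tilde u+\tilde v)+O(\sqrt{\mu_\varepsilon}).\tag{3.3}$$

We use two functionals:
$$\mathcal D_\varepsilon[Q]=\int\mu_\varepsilon(Q,\nabla Q),\qquad\mathcal H_\varepsilon[Q]=E_\varepsilon[Q]+\frac\sigma{m\varepsilon}\int\operatorname{div}(\zeta\nu)\,\chi(Q).$$
The first is coercive, and the second has a good time derivative. Since $\int_\Omega\operatorname{div}(\zeta\nu)=-|\Gamma|$, (2.5) gives
$$\varepsilon\mathcal H_\varepsilon=\varepsilon E_\varepsilon-\sigma|\Gamma|+O\big(|\Omega[Q]\triangle\Omega|+\varepsilon^2E_\varepsilon\big).\tag{3.4}$$

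Call a functional *lower order* if it has the form
$$\mathcal C_\varepsilon[Q]=\int\mathsf b(Q,\partial_\nu Q)+\mathsf a\big(Q,(Q,Y)\big)+\varepsilon^{-1}\beta\,\psi(Q).\tag{3.5}$$
Here $\mathsf a,\mathsf b$ are bilinear, and $\mathsf a,\mathsf b,\beta$ are smooth in $x$ and supported in the tube.

**Lemma 3.2.** *For a suitable $\mathsf a$,*
$$-\int\zeta N(\nabla Q)=\int L\zeta\,\partial_\nu u\,\big(u\Delta d+Q:D^2d\big)+\mathsf a\big(Q,(Q,Y)\big).\tag{3.6}$$
*This holds on $\mathbb T^3$ for $Q\in H^1$, and on $\Omega$ for $Q\in\mathcal A(\Omega)$. Consequently $\mathcal H_\varepsilon-\mathcal D_\varepsilon$ is lower order. If $\varepsilon E_\varepsilon[Q]\le C$, every lower-order functional satisfies*
$$|\mathcal C_\varepsilon[Q]|\le C\big(1+\mathcal D_\varepsilon[Q]^{1/2}\big).\tag{3.7}$$

*Proof.* The determinant part of $N$ is a combination, with smooth coefficients, of the tangential Jacobians $\nu\cdot(\nabla Q_{ij}\times\nabla Q_{kl})$. Integration by parts on the level sets of $d$ turns it into a term of type $\mathsf a$.

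Now regard $u,w$ as fields. The first bracket in $N$ equals
$$\big[\partial_\nu u\operatorname{div}w-\nabla u\cdot\partial_\nu w\big]-\partial_\nu u\,(u\Delta d+Q:D^2d)-2D^2d(w,\partial_\nu w).$$
Since $w\cdot\nu=0$, two integrations by parts give
$$\int\zeta\big[\partial_\nu u\operatorname{div}w-\nabla u\cdot\partial_\nu w\big]=\int\operatorname{div}(\zeta\nu)\,w\cdot\nabla u-\zeta D^2d(w,\nabla u).$$
The right side contains only tangential derivatives. On $\Omega$ there is no boundary term, because $w=0$ on $\Gamma$. This proves (3.6). The second claim follows from
$$\mathcal H_\varepsilon-\mathcal D_\varepsilon=-\int\zeta N+\varepsilon^{-1}\int\operatorname{div}(\zeta\nu)\,\psi.\tag{3.8}$$

If $\varepsilon E_\varepsilon\le C$, then $\|Q\|_2$ and $\varepsilon^{-1}\int F$ are bounded. So for (3.7) it suffices to estimate
$$\int|Q||\nabla Q|\le\|Q\|_2\|Z\|_2+C\varepsilon^{-1}\int(\zeta g+F).$$
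Use (3.2) for $Z$. For $\zeta g$, use (3.3) and integrate by parts. $\square$

## 4. Families with bounded excess

For $Q\in\mathcal A(\Omega)$ and $p\in\Gamma$, let $Q_*^p$ be the rotated profile with normal $\nu(p)$ that ends at $Q(p)$.

**Proposition 4.1.** *Suppose $\mathcal D_\varepsilon[Q_\varepsilon]\le C$ and $Q_\varepsilon\to Q$ in $L^2$, where $Q\in\mathcal N$ in $\Omega$ and $Q=0$ outside.*

*(i) Then $Q\in\mathcal A(\Omega)$. Put $P=1_\Omega\nabla Q$, $P_\varepsilon=\nabla Q_\varepsilon-P$ and*
$$\delta_\varepsilon=\int\mu_\varepsilon(Q_\varepsilon,P_\varepsilon)\ge0.$$
*Both $\|P\|_2$ and $\delta_\varepsilon$ are bounded. For every bounded function $h$ and every quadratic form $\mathsf q$ with bounded coefficients,*
$$\int h\,\mu_\varepsilon(Q_\varepsilon,\nabla Q_\varepsilon)=\int h\,\widetilde W(P)+\int h\,\mu_\varepsilon(Q_\varepsilon,P_\varepsilon)+o(1),\tag{4.1}$$
$$\int\mathsf q\big(Q_\varepsilon,U(\nabla Q_\varepsilon)\big)=\int\mathsf q\big(Q,U(P)\big)+O(\delta_\varepsilon)+o(1).\tag{4.2}$$

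*(ii) Every lower-order functional $\mathcal C_\varepsilon[Q_\varepsilon]$ converges to*
$$\int_\Omega\Big[\mathsf b(Q,\partial_\nu Q)+\mathsf a\big(Q,(Q,Y)\big)\Big]+\int_\Gamma\!\int_{\mathbb R}\Big[\mathsf b\big(Q_*^p,(Q_*^p)'\big)+\beta\,\psi(Q_*^p)\Big]dz\,dp.\tag{4.3}$$

*(iii) We have $\mathcal H_\varepsilon[Q_\varepsilon]=\mathcal H_0[Q]+\delta_\varepsilon+o(1)$, where*
$$\mathcal H_0[Q]=\int_\Omega W(\nabla Q)+\int_\Gamma\big(2L\gamma\,D^2d:Q+c_*\Delta d\big)\tag{4.4}$$
*and $c_*$ depends only on $L$.*

*Proof.* (i) By (3.2), $Q_\varepsilon\rightharpoonup Q$ in $H^1_{\rm loc}$ off $\Gamma$. Since $\mu_\varepsilon$ is a quadratic polynomial in its second argument,
$$\mu_\varepsilon(Q_\varepsilon,\nabla Q_\varepsilon)=\mu_\varepsilon(Q_\varepsilon,P_\varepsilon)+\widetilde W(P)+\big\{D\widetilde W(P_\varepsilon)\cdot P-\varepsilon^{-1}\zeta D\phi(Q_\varepsilon)\cdot P_\nu\big\}.$$
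On compact subsets of $\Omega$ the brace tends weakly to zero in $L^1$. For its first term, use $P_\varepsilon\rightharpoonup0$. For its second, use (2.6), the $L^2$ bound on $\varepsilon^{-1}\sqrt F$, and dominated convergence.

Exhausting $\Omega$ gives $\int\widetilde W(P)\le C$. Since $\mu_\varepsilon$ is a nonnegative quadratic polynomial with bounded Hessian, $\delta_\varepsilon$ is bounded too, and the brace is at most $C\mu_\varepsilon(Q_\varepsilon,P_\varepsilon)^{1/2}|P|$ in absolute value. Its integral over a thin neighbourhood of $\Gamma$ is thus uniformly small. This proves (4.1).

Next, $U(P_\varepsilon)\rightharpoonup0$ in $L^2(\mathbb T^3)$ and $\|U(P_\varepsilon)\|_2^2\le C\delta_\varepsilon$. This proves (4.2).

The function $(\tilde u-u)(Q_\varepsilon)$ is bounded in $H^1$ *across* $\Gamma$. Indeed, (2.7) controls its normal derivative, and $|Y|+|Q_\varepsilon|$ controls its tangential derivatives. Its limit is $0$ outside $\Omega$ and $(n\cdot\nu)^2$ inside. Hence $(n\cdot\nu)^2$ has zero trace, and $Q\in\mathcal A(\Omega)$.

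(ii) The $\mathsf a$-term converges because $Y$ converges weakly. The other terms converge away from $\Gamma$. It remains to treat them on $\{|d|<r_1\}$, where $r_1$ is chosen so that $\zeta\ge\frac12$ for $|d|\le2r_1$.

Let $J_\varepsilon(p)$ be their integral, including the Jacobian, over the normal segment $|r|<r_1$ through $p$. By (2.5) and (2.7), the integrand is bounded by
$$C\big(|Q_\varepsilon|\sqrt{\mu_\varepsilon}+\varepsilon\mu_\varepsilon+\varepsilon^{-1}g\big).\tag{$*$}$$
Testing (3.3) with a cutoff gives
$$|J_\varepsilon(p)|\le C\int_{-2r_1}^{2r_1}\big[(1+|Q_\varepsilon|)(1+\sqrt{\mu_\varepsilon})+\varepsilon\mu_\varepsilon\big]dr.$$
As $Q_\varepsilon$ converges in $L^2$, the $J_\varepsilon$ are equi-integrable on $\Gamma$.

Pass to a subsequence that converges in $L^2$ on almost every segment. The set of $p$ with $\int\mu_\varepsilon\,dr>A$ has measure at most $C/A$. By Vitali's theorem, it is enough to prove convergence of $J_\varepsilon(p)$ on one segment, along any subsequence for which $\int\mu_\varepsilon\,dr\le A$.

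On such a segment $Q_\varepsilon$ converges locally uniformly off $r=0$. Choose $h_\varepsilon\to0$ at which $\tilde u=\frac16$, and put $q_\varepsilon(z)=Q_\varepsilon(p+(h_\varepsilon+\varepsilon z)\nu)$. Then
$$\int X(q_\varepsilon,q_\varepsilon')\,dz\le2A\varepsilon .$$
By (2.7), $q_\varepsilon$ is locally bounded and $q_\varepsilon'-D\chi(q_\varepsilon)\to0$ in $L^2$. So a subsequence converges in $H^1_{\rm loc}$ to a curve $q$ with $X=0$.

In the variable $r$, the function $\tilde u-u$ is bounded in $H^1$ and tends to zero for $r<0$. Hence $\tilde u=u$ along $q$. By Lemma 2.2, $q$ is a rotated profile.

On the interval $(h_\varepsilon+\varepsilon\ell,\eta)$, (3.3) gives
$$\limsup_{\varepsilon\to0}\int\varepsilon^{-1}g\,dr\le\tfrac56-(u_*+v_*)(\ell)+C\sqrt{A\eta}.$$
The analogous bound holds on $(-\eta,h_\varepsilon-\varepsilon\ell)$. By $(*)$ and (2.7), both the contribution of these intervals to $J_\varepsilon$ and the variation of $Q_\varepsilon$ on them become arbitrarily small as $\ell\to\infty$ and $\eta\to0$. Therefore $q(+\infty)=Q(p)$, so $q=Q_*^p$, and $J_\varepsilon(p)$ has the limit stated in (4.3).

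(iii) Apply (4.1) with $h=1$, and apply (ii) to (3.8), using (3.6) both on $\mathbb T^3$ and on $\Omega$. The bulk terms add up to $\int_\Omega(\widetilde W-\zeta N)=\int_\Omega W$. For the surface term, note that
$$Q_*^p:D^2d=\big(\tfrac12u_*-v_*\big)\Delta d+2v_*D^2d(n,n).$$
So the surface density is $2L\gamma D^2d(n,n)$ plus a constant multiple of $\Delta d$. $\square$

A *recovery family* for $Q\in\mathcal A(\Omega)$ is a family $Q_\varepsilon\to Q$ in $L^2$ with $\kappa_\varepsilon=O(\varepsilon)$ and $\mathcal H_\varepsilon[Q_\varepsilon]\to\mathcal H_0[Q]$. Here $\kappa_\varepsilon$ is computed relative to $\Omega$. By (iii), the last condition says that no energy is wasted at order one.

**Proposition 4.2.** *Let $Q\in\mathcal A(\Omega)$, and let $Q^e$ be its even reflection along normals. Let $\eta$ be a cutoff supported in the tube and equal to $1$ near $\Gamma$. Then*
$$Q_\varepsilon=Q+\eta\Big[\big(2v_*(\tfrac d\varepsilon)-1_\Omega\big)Q^e+\big(u_*-\tfrac23v_*\big)(\tfrac d\varepsilon)\,\big(\tfrac12I-\tfrac32\nu\otimes\nu\big)\Big]\tag{4.5}$$
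*is a recovery family.*

*Proof.* We have $|Q_\varepsilon-Q|\le Ce^{-c|d|/\varepsilon}$. Off $\Gamma$, $\mu_\varepsilon\to\widetilde W(P)$ in $L^1_{\rm loc}$. We claim that for small $r$,
$$\limsup_{\varepsilon\to0}\int_{|d|<r}\mu_\varepsilon\le C\int_{0<d<r}(1+|\nabla Q|^2).\tag{4.6}$$
The tangential derivatives and the $(1-\zeta)$-part of (3.1) contribute at most $C(1+|\nabla Q^e|^2)$ pointwise.

On the normal line through $p$, in the variable $z=d/\varepsilon$, the field is
$$Q_*^p+2v_*R,\qquad R(z)=Q^e(p+\varepsilon z\nu)-Q(p).$$
Expand $\int_{|z|<r/\varepsilon}(K+F)\,dz$ about $Q_*^p$. Up to exponentially small errors, the constant term cancels the increment of $\phi$, and the linear term vanishes by the Euler–Lagrange equation. The remainder of $F$ is
$$4v_*^2\int_0^1(1-s)\,D^2F(Q_*^p+2sv_*R)[R,R]\,ds.$$
This is $O(e^{-c|z|}|R|^2)$. For $z<0$ this follows from the factor $v_*^2$. For $z>0$, replacing the profile by its limit changes the expression by that amount and turns it into $F(Q(p)+R)=0$.

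Since $R(0)=0$, Hardy's inequality now gives
$$\int\big(X+|w'|^2\big)\,dz\le C\int|R'|^2dz+O(e^{-c/\varepsilon}).$$
Dividing by $\varepsilon$ and integrating over $\Gamma$ proves (4.6).

Hence $\mathcal D_\varepsilon\to\int\widetilde W(P)$, that is, $\delta_\varepsilon\to0$. Proposition 4.1(iii) and (3.4) finish the proof. $\square$

The class $\mathcal A(\Omega)$ is never empty. Take a smooth vector field tangent to $\Gamma$ with only nondegenerate zeros, and normalize it. Its point singularities have finite Dirichlet energy in dimension three.

**Proof of Theorem 2.** Assume $\varepsilon E_\varepsilon\le C$. Take finitely many constant unit vectors $\nu_i$ and smooth functions $\zeta_i\ge0$ with $\sum\zeta_i\le1$. Lemmas 2.2 and 3.1 give
$$\varepsilon E_\varepsilon\ge\sum_i\int\zeta_i\big(\partial_{\nu_i}\phi_{\nu_i}(Q_\varepsilon)-\varepsilon N_{\nu_i}(\nabla Q_\varepsilon)\big).$$
After integration by parts, the minors contribute $O(\varepsilon\|Q_\varepsilon\|_2\|\nabla Q_\varepsilon\|_2)=O(\sqrt\varepsilon)$. By (2.5), $\phi_{\nu_i}(Q_\varepsilon)\to\sigma1_\Omega$ in $L^1$. Hence
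$$\liminf\varepsilon E_\varepsilon\ge-\sigma\sum_i\int_\Omega\partial_{\nu_i}\zeta_i .$$
The supremum of the right side is $\sigma\operatorname{Per}(\Omega)$.

The upper bound follows from Proposition 4.2 and (3.4) for smooth sets. For general sets, approximate by smooth sets in volume and perimeter. $\square$

## 5. Proof of Theorem 3

The functionals above now depend on time through $\Omega_t$. The energy decreases, so $\varepsilon E_\varepsilon[Q_\varepsilon(t)]\le C$.

### 5.1. Transport

Let $p(t)\in\Gamma_t$ denote the normal trajectories. Let $B$ be a smooth vector field that agrees in the tube with the velocity of $p(t)+r\nu(p(t),t)$. In the tube, its flow preserves $d$ and maps normal lines isometrically to normal lines.

Put $\dot\nu=(\partial_t+B\cdot\nabla)\nu$ and $J_\nu x=\nu\times x$. Let $\omega_0$ be a smooth antisymmetric matrix field that is given in the tube by
$$\omega_0=\dot\nu\otimes\nu-\nu\otimes\dot\nu+\tau J_\nu .$$
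Here $\tau$ is any smooth function that is constant along normals. Thus $\omega_0$ is constant along normals, and $\omega_0\nu=\dot\nu$.

For an antisymmetric field $\omega$, define
$$\mathring Q=\partial_tQ+B\cdot\nabla Q-[\omega,Q].$$
Let $\mathcal T_{s,t}Q$ be the solution at time $s$ of $\mathring Q=0$ with value $Q$ at time $t$. It is obtained by composing with the flow and conjugating by rotations. For a time-dependent functional $\mathcal J$, set
$$\dot{\mathcal J}[Q]=\frac d{ds}\Big|_{s=t}\mathcal J_s[\mathcal T_{s,t}Q].$$
The chain rule then reads $\frac d{dt}\mathcal J[Q(t)]=\int\frac{\delta\mathcal J}{\delta Q}\cdot\mathring Q+\dot{\mathcal J}[Q(t)]$. With (1.1), it gives
$$\frac d{dt}\mathcal H_\varepsilon[Q_\varepsilon]=\int(G_\varepsilon-\mathring Q_\varepsilon)\cdot\mathring Q_\varepsilon+\dot{\mathcal H}_\varepsilon[Q_\varepsilon],\tag{5.1}$$
where
$$G_\varepsilon=B\cdot Z-[\omega,Q_\varepsilon]+\varepsilon^{-1}\Big(\zeta B\cdot\nu+\frac\sigma m\operatorname{div}(\zeta\nu)\Big)D\chi.$$
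On $\Gamma_t$ the last bracket equals $-\partial_td+\frac\sigma m\Delta d$, which vanishes by (1.2). Therefore
$$G_\varepsilon=B\cdot Z-[\omega,Q_\varepsilon]+O\big(\varepsilon^{-1}|d|\sqrt F\big).\tag{5.2}$$

Take $\omega=\omega_0$. The transport then rotates $\nu$, $Q$ and $\partial_\nu Q$ together. So it leaves $\zeta$, $F$, $\psi$, $K(\partial_\nu Q)$ and $X(Q,\varepsilon\partial_\nu Q)$ unchanged along trajectories. The gradient changes at a rate linear in $(Q,\nabla Q)$. Since level sets of $d$ go to level sets, $Y$ changes at a rate linear in $(Q,Y)$ only. By (3.1),
$$\dot{\mathcal D}_\varepsilon[Q]=\int\mu_\varepsilon\operatorname{div}B+\mathsf q\big(Q,U(\nabla Q)\big),\tag{5.3}$$
where $\mathsf q$ has bounded coefficients independent of $\varepsilon$. For $\mathcal D_0[Q]=\int_\Omega\widetilde W(\nabla Q)$ the same formula holds, with the same $\mathsf q$ and with $\widetilde W$ in place of $\mu_\varepsilon$.

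Let $\mathcal C_\varepsilon=\mathcal H_\varepsilon-\mathcal D_\varepsilon$. After a change of variables, $\mathcal C_{\varepsilon,s}[\mathcal T_{s,t}Q]$ is a functional of the form (3.5) at time $t$, with coefficients smooth in $s$. Hence **$\dot{\mathcal C}_\varepsilon$ is also lower order**.

### 5.2. Parts (a) and (b)

Take $\omega=\omega_0$ with $\tau=0$. Equations (5.1)–(5.3), (3.2) and (3.7) give
$$\frac d{dt}\mathcal H_\varepsilon+\tfrac12\|\mathring Q_\varepsilon\|_2^2\le C(1+\mathcal D_\varepsilon),\qquad|\mathcal H_\varepsilon-\mathcal D_\varepsilon|\le\tfrac12\mathcal D_\varepsilon+C.$$
By (3.4), $\varepsilon\mathcal H_\varepsilon(0)\le C\kappa_\varepsilon$. Gronwall's inequality yields
$$\sup_{t\le T}\mathcal D_\varepsilon+\int_0^T\|\mathring Q_\varepsilon\|_2^2\,dt\le C\kappa_\varepsilon/\varepsilon.\tag{5.4}$$

To identify the phases, let $\theta(Q)\in[0,1]$ be a smooth function of $|Q|$, equal to $0$ for $|Q|\le\frac14$ and to $1$ for $|Q|\ge\frac12$. Then $|D\theta|^2+|\theta-1_{\{|Q|>1/2\}}|\le CF$. Let $\bar d$ be a smooth monotone truncation of $d$, equal to $d$ near $\Gamma_t$ and locally constant outside the tube. Put
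$$\mathcal B(t)=\int\bar d\,\big(1_{\Omega_t}-\theta(Q_\varepsilon)\big)=\int|\bar d|\,\big|1_{\Omega_t}-\theta(Q_\varepsilon)\big|.$$
Both $\bar d$ and $\Omega_t$ are transported by $B$. Hence
$$\mathcal B'\le C\mathcal B+C\varepsilon\,\mathcal D_\varepsilon^{1/2}\|\mathring Q_\varepsilon\|_2,$$
and (5.4) gives $\mathcal B\le C\kappa_\varepsilon$. Splitting the domain at $|d|=\sqrt{\kappa_\varepsilon}$, we obtain $|\Omega[Q_\varepsilon]\triangle\Omega_t|\le C\sqrt{\kappa_\varepsilon}$. The energy estimate follows from (3.4). This proves (a).

Now let $\kappa_\varepsilon=O(\varepsilon)$. By (5.4), $Q_\varepsilon$ is bounded in $L^\infty_tH^1_x\cap H^1_tL^2_x$ on closed cylinders that avoid the interface. It is also bounded in $L^\infty_tL^4_x$ globally. The Arzelà–Ascoli theorem gives compactness in $C([0,T];L^2)$. By (a), Proposition 4.1 applies at every time, and so $Q(t)\in\mathcal A(\Omega_t)$ with a uniform bound. Suitable data are provided by Proposition 4.2. This proves (b).

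### 5.3. Part (c)

Let $Q$ be a subsequential limit, put $R=Q-\bar Q$, and let $\delta_\varepsilon(t)$ be as in Proposition 4.1. Below, $o(1)$ denotes uniformly bounded functions of $t$ that tend to zero pointwise. The $H^1$ norm of $R$ is taken over $\Omega_t$.

**Step 1: a transport that carries $\bar Q$.** On $\Gamma_t$, the $\omega_0$-transport preserves the circles $\mathcal N_\nu$. The tangent line of this circle at $\bar Q$ is spanned by $[J_\nu,\bar Q]$. So we can choose $\tau$ such that
$$V:=\partial_t\bar Q+B\cdot\nabla\bar Q-[\omega_0,\bar Q]$$
vanishes on $\Gamma_t$.

Put $\omega_1=[V,\bar Q]$ in $\Omega_t$, and extend it to a smooth antisymmetric field. Then $\omega_1=O(|d|)$. Since $V\in T_{\bar Q}\mathcal N$, we have $[\omega_1,\bar Q]=V$. From now on $\omega=\omega_0+\omega_1$, so that $\mathcal T_{s,t}\bar Q(t)=\bar Q(s)$.

**Step 2: the limit of the transport derivative.** We claim that
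$$\dot{\mathcal H}_\varepsilon[Q_\varepsilon]=\dot{\mathcal H}_0[Q]+O(\delta_\varepsilon)+o(1).\tag{5.5}$$

Consider first the transport by $(B,\omega_0)$. For $\dot{\mathcal D}_\varepsilon$, the claim follows from (5.3), (4.1) and (4.2). For $\dot{\mathcal C}_\varepsilon$, apply (4.3). That formula is linear in the coefficients, and the transport maps profiles to profiles. So the limit is the transport derivative of $\mathcal H_0-\mathcal D_0$.

The field $\omega_1$ adds the term
$$\int DW(\nabla Q_\varepsilon)\cdot\nabla[\omega_1,Q_\varepsilon]+\frac\sigma{m\varepsilon}\int\operatorname{div}(\zeta\nu)\,D\chi\cdot[\omega_1,Q_\varepsilon].$$
By (2.6), the second term is at most $C\varepsilon^{-1}\int|d|F\le C\mathcal D_\varepsilon^{1/2}(\int F)^{1/2}=O(\sqrt\varepsilon)$.

Split the first integrand using the weights $1-\zeta$ and $\zeta$. The first piece is of the type in (4.2). In the second, substitute $\nabla Q_\varepsilon=\nu\otimes M+Y$. There are three kinds of terms.

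- The term quadratic in $M$ is $M:[\omega_1,M]+L\,M\nu\cdot[\omega_1,M]\nu$. It vanishes because $\nu$ is an eigenvector of $M$.
- The terms containing $Y$ are of the type in (4.2), because every product of $M$ with $Y$ carries the factor $\omega_1=O(|d|)$.
- The remaining term, $\zeta\,DW(\nu\otimes M)\cdot[\nabla\omega_1,Q_\varepsilon]$, is lower order. Its surface contribution in (4.3) is zero. Indeed, $\nabla\omega_1=\nu\otimes\partial_\nu\omega_1$ on $\Gamma$. In the frame $(n,l,\nu)$, the matrix $(Q_*^p)'$ is diagonal and $[\partial_\nu\omega_1,Q_*^p]$ has zero diagonal.

The added term is therefore $\int_\Omega DW(\nabla Q)\cdot\nabla[\omega_1,Q]+O(\delta_\varepsilon)+o(1)$. This integral is exactly the contribution of $\omega_1$ to $\dot{\mathcal H}_0[Q]$, which proves (5.5).

**Step 3: the relative energy of the limit.** For a constant $k$ to be chosen, define
$$\Lambda[Q]=\int_{\Omega_t}\partial_t\bar Q:(Q-\bar Q)+k|Q-\bar Q|^2,\qquad\mathcal R[Q]=\mathcal H_0[Q]-\mathcal H_0[\bar Q]+\Lambda[Q].$$
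Expanding (4.4) and integrating by parts gives
$$\mathcal R[Q]=\int_{\Omega_t}\big(W(\nabla R)+k|R|^2+\Xi:R\big)+\int_{\Gamma_t}\Xi_\Gamma:R,\tag{5.6}$$
where $\Xi=\partial_t\bar Q-\mathcal L\bar Q$ and
$$\Xi_\Gamma:R=2L\gamma\,D^2d:R-\partial_\nu\bar Q:R-L\operatorname{div}\bar Q\cdot R\nu .$$
Testing with $n\otimes l+l\otimes n$, we see that (1.3) gives
$$\Xi\perp T_{\bar Q}\mathcal N,\qquad\Xi_\Gamma\perp T_{\bar Q}\mathcal N_\nu .$$
Both $Q$ and $\bar Q$ take values in $\mathcal N$, and their traces lie in $\mathcal N_\nu$. So the two linear integrands in (5.6) are $O(|R|^2)$. The trace inequality $\|R\|_{L^2(\Gamma_t)}^2\le C\|R\|_2\|R\|_{H^1}$ then gives, for large $k$,
$$\mathcal R[Q]\ge c\|R\|_{H^1}^2.$$

The transport carries $\bar Q$, $\mathcal N$, and the circles $\mathcal N_\nu$ on $\Gamma_t$. It therefore carries the two normal spaces, so $\mathring\Xi$ and $\mathring\Xi_\Gamma$ are normal as well. Differentiating (5.6) along the transport gives
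$$|\dot{\mathcal R}[Q]|\le C\|R\|_{H^1}^2.$$

**Step 4: conclusion.** In $\Omega_t$ we have $\partial_t\bar Q=-B\cdot\nabla\bar Q+[\omega,\bar Q]$. Apply (3.2) to $(Q_\varepsilon,P_\varepsilon)$ and use (5.2). This gives
$$\Big\|G_\varepsilon+\frac{\delta\Lambda}{\delta Q}[Q_\varepsilon]\Big\|_2^2\le C\big(\delta_\varepsilon+\|R\|_{H^1}^2\big)+o(1).$$
The functionals $\Lambda$ and $\dot\Lambda$ are continuous on $L^2$. Combining (5.1), Young's inequality, (5.5) and Step 3, we get
$$\frac d{dt}\big(\mathcal H_\varepsilon[Q_\varepsilon]+\Lambda[Q_\varepsilon]-\mathcal H_0[\bar Q]\big)\le C\big(\delta_\varepsilon+\mathcal R[Q]\big)+o(1).$$
By Proposition 4.1(iii), the differentiated quantity equals $\delta_\varepsilon+\mathcal R[Q]+o(1)$. At $t=0$ it tends to zero, because the data form a recovery family.

Integrate in time and apply the reverse Fatou lemma. The bounded nonnegative function $y(t)=\limsup\delta_\varepsilon(t)+\mathcal R[Q(t)]$ satisfies $y(t)\le C\int_0^ty$. Hence $y\equiv0$.

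So every subsequential limit equals $\bar Q$, and $\delta_\varepsilon(t)\to0$ for each $t$. By (3.2), this gives the local $H^1$ convergence. $\square$

## 6. Proof of Theorem 4

In this section constants are independent of $L$. Write $y=x_2$ and $z=x_3$. The mechanism is that twist is not penalized by $L$, as in the Lonberg–Meyer instability [16]. The refinement in part (b) follows the branching idea of Kohn–Müller [17].

**(a)** Put $V=1+6\rho-9v+\frac92u$. By (2.1), this is the coefficient of $w_1^2$ in the expansion of $F$ at a diagonal matrix. Also $f_u+\frac12f_v=(\frac32u+v)V$.

Translate the profile so that $u_*(0)=\frac14$, and consider $(u_*,v_*)(\sqrt L\,\cdot)$ as $L\to\infty$. Both components are bounded and monotone, and the first is uniformly Lipschitz by (2.4). By Helly's theorem, a subsequence converges pointwise to a pair $(u,v)$ with $u$ continuous. Passing to the limit in (2.4), in the sense of distributions,
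$$u(0)=\tfrac14,\qquad u''=\big(\tfrac32u+v\big)V,\qquad f_v(u,v)=0 .$$

Suppose $V\ge0$ almost everywhere. Then $u$ is convex and bounded, so $u\equiv\frac14$ and $V=0$. But $V=f_v=0$ with $u\geq0$ forces $v=\frac32u$ and $1-9u+18u^2=0$. This excludes $u=\frac14$.

Hence $V<0$ on a set of positive measure. Choose $\varphi\in C_c^\infty(\mathbb R)$ and $k>0$ with $\int(V+k^2)\varphi^2<0$. With $a(z)=\varphi(z/\sqrt L)$, take the symmetric perturbation whose only independent nonzero entries are
$$R_{13}=a(z)\cos ky,\qquad R_{12}=-k^{-1}a'(z)\sin ky .$$
It is divergence free. The quadratic part of the energy, averaged over $y$, is
$$\frac{\sqrt L}2\Big(\int(V+k^2)\varphi^2+o(1)\Big)<0 .$$
Every sequence $L\to\infty$ has such a subsequence, so (a) follows.

**(b)** *A divergence corrector.* Let $M(y,z)\in\mathcal S$ be smooth and periodic in $y$. Suppose $Me_2=c(z)e_2$, and that $Me_3$ has zero mean in $y$ for each $z$. Let $\partial_y^{-1}$ denote the mean-zero primitive. Define a symmetric traceless field $\hat M$ by
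$$\hat M_{12}=-\partial_y^{-1}\partial_zM_{13},\qquad\hat M_{23}=-\partial_y^{-1}\partial_zM_{33},\qquad\hat M_{22}=-\hat M_{11}=\partial_y^{-2}\partial_z^2M_{33},$$
and $\hat M_{13}=\hat M_{33}=0$. Then $\operatorname{div}(M+\hat M)=0$. Moreover, $\hat M=0$ on any slab where $M$ is independent of $z$.

*A period-tripling deformation.* For $|\tau|<1$, let $M[\tau]\in\mathcal N$ have director $(\sqrt{1-\tau^2},0,\tau)$. Fix a smooth $\eta:[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$. Put
$$\tau(y,z)=\sqrt{\tfrac23}\,\Big(\cos\tfrac{\pi\eta(z)}2\,\sin3y+\sin\tfrac{\pi\eta(z)}2\,\sin y\Big).$$

We check that $|\tau|<1$. If $\sin y\sin3y\le0$, then $\tau^2\le\frac23$. Otherwise $s=\sin^2y<\frac34$, and $\frac32\tau^2\le s+\sin^23y$. This is less than $\frac32$ when $s<\frac12$. When $\frac12\le s<\frac34$, it equals $s+s(3-4s)^2\le2s<\frac32$.

The mean of $\tau^2$ in $y$ is $\frac13$, and $\tau(y+\pi,z)=-\tau(y,z)$. So $M[\tau]e_3$ has zero mean, and the corrector applies.

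*The construction.* Let $J$ be the least integer with $9^J\ge L$. Stack the following layers, measuring $z$ from the bottom of each.

1. A layer of thickness $1$ carrying $M+\hat M$, where $M=\eta(z)M[\sqrt{2/3}\sin y]$. It is divergence free, so its energy per unit area is at most $C$.

2. For each $\ell=3,3^2,\dots,3^J$, a layer of thickness $\ell^2$ carrying $M+\hat M$, where $M=M[\tau(y/\ell,z/\ell^2)]$. Here $\operatorname{div}Q=0$ and $|\nabla Q|+|\hat M|\le C/\ell$. Hence $F\le C/\ell^2$, and the layer costs at most $C$.

3. With $\ell=3^J$, a layer of thickness $\ell^2$ carrying $M\big[(1-\eta(z/\ell^2))\sqrt{2/3}\sin(y/\ell)\big]$. Here $F=0$, $|\nabla Q|\le C/\ell$ and $|\operatorname{div}Q|\le C/\ell^2$. The layer costs at most $C+CL/\ell^2\le C$.

The layers join smoothly, have common period $2\pi3^J$, and connect $0$ to $e_1\otimes e_1-\frac13I$. The total cost is at most $C(J+2)\le C\log L$.

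Finally, rescale this field by $\varepsilon$, along a sequence for which its period divides that of the torus. Place it and its mirror image at the two faces of a slab $\Omega$. The nematic regions converge to $\Omega$, and $\varepsilon E_\varepsilon\le C\log L\,\operatorname{Per}(\Omega)$. Since $\sigma\ge c\sqrt L$, the lower bound of Theorem 2 fails for large $L$. $\square$
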